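\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\De}{\Delta}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Absolute continuity in Sinai's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<a<1$ and let $Z_1,Z_2,\dots$ be independent random variables taking the values $1\pm a$ with equal probabilities. Sinai asked for which $a$ the law of
\[
1+Z_1+Z_1Z_2+Z_1Z_2Z_3+\cdots
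\]
is absolutely continuous. We prove that this is the case for every sufficiently small $a$, and that the density lies in $L^p$ with $p=a^{-1/500}$.

There is no exceptional set of parameters and no arithmetic hypothesis. In particular, Lehmer's conjecture is not assumed.
\end{abstract}
\maketitle

\section{Introduction}

Let $0<a<1$ and let $Z_1,Z_2,\dots$ be independent, each equal to $1+a$ or $1-a$ with probability $1/2$. Since $\EE\log Z_1<0$, the series
\[
1+Z_1+Z_1Z_2+Z_1Z_2Z_3+\cdots
\]
converges almost surely. Its law $\nu_a$ is the self-similar measure of the maps $x\mapsto1+(1\pm a)x$, which contract only on average. Motivated by a statistical version of the $3n+1$ problem, Sinai asked for which $a$ this measure is absolutely continuous. The question is recorded by Peres, Simon and Solomyak \cite{PSS}. They note that $\nu_a$ is singular for $a>\sqrt3/2$, predict absolute continuity for almost every smaller $a$, and prove this for a randomly perturbed model.

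The aim of this paper is to answer Sinai's question for \emph{all} small $a$. Our main result is the following.

\begin{thm}\label{main}
There exists $a_0>0$ such that for every $a\in(0,a_0)$ the measure $\nu_a$ is absolutely continuous. Its density belongs to $L^p(\R)$ for $p=a^{-1/500}$.
\end{thm}

Along the way we estimate $\widehat\nu_a(\xi)=\int e^{2\pi i\xi x}\,d\nu_a(x)$.

\begin{thm}\label{decay}
Let $a\in(0,a_0)$ and $A=a^{-1/200}$. Then
$|\widehat\nu_a(\xi)|\le(\log|\xi|)^{-A/20}$ for all sufficiently large $|\xi|$.
\end{thm}

Earlier results on absolute continuity of self-similar measures on the line are mainly of two kinds. Some hold for almost every parameter; see \cite{Er} for Bernoulli convolutions and \cite{SSS} for non-homogeneous contracting systems. Others concern algebraic parameters; see Garsia \cite{Ga}, Varj\'u \cite{Va}, and Kittle and Kogler \cite{KK,KK2}. The closest of these is \cite{KK}, which allows contraction on average but requires a bound on the exponential separation rate. Absolute continuity for all contraction ratios near $1$ was obtained by Lindenstrauss and Varj\'u \cite{LV} in dimension at least three, using a spectral gap for the rotations. For Bernoulli convolutions the analogous statement is open. To our knowledge, Theorem~\ref{main} was not known on any interval of values of $a$.

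The paper is arranged as follows. In Section~2 we deduce both theorems from two estimates for a random walk, Propositions~\ref{approx} and~\ref{alg}. The first is proved in Section~3 and the second in Section~4.

\section{Proof of Theorem \ref{main} and Theorem \ref{decay}}

We begin by restating the problem in terms of a walk on $\Z^2$. Throughout, $c$ and $C$ are positive absolute constants which may change from line to line, and $a$ is sufficiently small. Put
\[
u=1-a^2,\quad v=\frac{1+a}{1-a},\quad \chi=\log\frac1u,\quad A=a^{-1/200},\quad \Lambda=A^6 .
\]
A \emph{site} is a point $x=(t,s)\in\Z^2$. We call $t$ its time and write $\langle x\rangle=u^tv^s$. Then $Z_1\cdots Z_{2n}=\langle X_n\rangle$, where $(X_n)$ is the random walk with steps $(1,1),(1,0),(1,-1)$ of probabilities $\frac14,\frac12,\frac14$. The step $(1,0)$ is called \emph{straight}.

Our series equals $\sum_n\langle X_n\rangle(1+Z_{2n+1})$. Given the walk, the variables $Z_{2n+1}$ at the straight steps are still independent and fair. Let $\|\cdot\|$ denote the distance to $\Z$. Since $|\cos\pi y|\le e^{-\|y\|^2}$, we get
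\begin{equation}\label{fourier}
\Bigl|\widehat\nu_a\Bigl(\frac{\eta}{2a}\Bigr)\Bigr|\le\EE\,e^{-\E_\eta},\qquad
\E_\eta=\sum_{n:\ X_{n+1}-X_n=(1,0)}\|\eta\langle X_n\rangle\|^2 .
\end{equation}

For a fixed frequency $\eta$ write
\[
\eta\langle x\rangle=K(x)+\e(x),\qquad K(x)\in\Z,\quad |\e(x)|\le1/2.
\]
The \emph{level} of $x$ is $\log|\eta\langle x\rangle|$, and $x$ is \emph{hot} if $|\e(x)|\ge1/8$. Let each straight step from a site $x$ receive a \emph{mark}, independently, with probability $1-e^{-\e(x)^2}$. Then $\EE e^{-\E_\eta}$ is the probability that there are no marks. Given the past, the step from $x$ is marked with probability at least $\e(x)^2/3$. Define
\[
\Psi(\la)=\sup_{|\eta|\ge e^\la}\PP\bigl(\text{no mark occurs before the level first drops to $\la/100$ or below}\bigr).
\]

Here is an outline of the proof. We show that $\Psi(2^j)$ is very small on average over $j$, which gives Theorem~\ref{decay}. Applied to differences of frequencies, the same bound shows that few frequencies have small $\E_\eta$ on a given path. This gives Theorem~\ref{main}, by a count in the spirit of Erd\H os \cite{Er}.

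If $\Psi(\la)$ is not small, a pigeonhole argument of Thue and Pisot (see \cite{Sa}) produces an algebraic number close to $u$. As in Breuillard and Varj\'u \cite{BV1}, distinct approximations repel each other, so it remains to treat an extremely good approximation. In that case the integers $K(x)$ are governed, away from the hot sites, by an algebraic number which we call the label. The product formula, used as in Garsia's separation lemma \cite{Ga}, forces the label to change many times. An entropy argument shows that every change carries a definite risk of a mark.

\subsection{Preliminaries}
For $Q\in\Z[X]$ let $\|Q\|_1$ be the sum of the moduli of its coefficients and $M(Q)$ its Mahler measure, so that $M(Q)\le\|Q\|_1\le2^{\deg Q}M(Q)$. For an algebraic number $\theta\ne0$, let $d=d(\theta)$ be its degree and $\mu=\mu(\theta)$ the logarithm of the Mahler measure of its minimal polynomial over $\Z$. Note that $\mu\ge|\log|\theta||$. We use the following known facts.

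\begin{itemize}
\item[(C1)] (Liouville's inequality.) If $Q\in\Z[X]$ and $Q(\theta)\neq0$, then $|Q(\theta)|\ge\|Q\|_1^{-d}e^{-\mu\deg Q}$.
\item[(C2)] (Mahler's discriminant bound \cite{Ma}.) Let $G\in\Z[X]$ have degree $n$ and simple roots. Then the distances between its roots, and the values of $|G'|$ at its roots, are at least $\exp(-Cn(\log M(G)+\log2n))$.
\item[(C3)] (Siegel's lemma \cite{BoV}.) There is a non-zero $Q\in\Z[X]$ with $Q(\theta)=0$, $\deg Q<2d$ and $\log\|Q\|_1\le C(\mu+\log2d)$.
\item[(C4)] (Dobrowolski \cite{Do}, Smyth \cite{Sm}.) If $\theta$ is not a root of unity, then $\mu\ge c/\log^3(3d)$. If $\mu<1/4$, then $1/\theta$ is a conjugate of $\theta$.
\item[(C5)] (Breuillard and Varj\'u \cite[Theorem 5]{BV2}.) The sums $\sum_{i<n}c_i\theta^i$ with $c_i\in\{0,1\}$ take at least $\exp(cn\min(1,\mu))$ distinct values.
\end{itemize}

We also use the standard bounds for $p_t(s)=\PP(X_t=(t,s))$, namely
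\[
p_t(s)\le Ct^{-1/2}e^{-cs^2/t},\qquad p_t(s)\ge ct^{-1/2}\quad(|s|\le20\sqrt t,\ t\ge C).
\]
For functions on $\Z^2$ put $Uf(t,s)=f(t+1,s)$, $Vf(t,s)=f(t,s+1)$ and $W=U(V+2+V^{-1})/4$. The \emph{cone of height $h$} at $x$ is the set of sites which can be reached from $x$ in at most $h$ steps.

\begin{lem}\label{smooth}
If the cone of height $2k\ge2$ at $x$ contains no hot site, then $WK(x)=K(x)$ and
\[
|(1-U)^k\e(x)|^2\le2^{-k}\,\EE_x\,\e(X_{2k})^2 .
\]
\end{lem}

\begin{proof}
Since $\EE Z_1=1$, the function $\langle\cdot\rangle$ is fixed by $W$. At the sites of the cone of height less than $2k$, the integer $4(WK-K)=4(\e-W\e)$ has modulus less than $1$, so it vanishes.

Let $\zeta_i=-1$ if the $i$th step is straight, and $\zeta_i=1$ otherwise. These are independent fair signs. For every $k$-element set $I\subset\{1,\dots,2k\}$,
\[
\EE_x\Bigl[\e(X_{2k})\prod_{i\in I}\zeta_i\Bigr]=W^k(W-U)^k\e(x)=(1-U)^k\e(x).
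\]
Now apply Bessel's inequality and $\binom{2k}k\ge2^k$.
\end{proof}

\begin{lem}\label{hit}
{\rm(i)} Consider a finite set of hot sites. Suppose that the walk visits on average $m$ of them, and that the walk from any one of them visits on average at most $m'$ others. Then a mark occurs at one of them with probability at least $cm/(1+m')$.

{\rm(ii)} Let $n\ge C$ and $\log n\le w\le\sqrt n$. If every rectangle $[n,2n]\times[s-w,s+w]$ with $|s|\le\sqrt n$ contains a hot site, then a mark occurs within $2n+1$ steps with probability at least $c/w$.
\end{lem}

\begin{proof}
The number of visits has second moment at most $m(1+2m')$, which gives (i). For (ii), choose one hot site in each rectangle with $s\in3w\Z$. Then $m\ge c/w$. Since $p_t(s)\le C/|s|$, we also have $m'\le C(\log n)/w\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{decay}}
The next two propositions are proved in Sections 3 and 4.

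\begin{pro}\label{approx}
Let $\la\ge A^{1/8}$ and $\Psi(\la)>\exp(-a^{-1/4})$. Then $\log\la>a^{-1/6}$, and there is a real algebraic number $\theta$ with
\[
d(\theta)\le\la^{0.8},\qquad\mu(\theta)\le\la^{0.02},\qquad|u-\theta|\le\exp(-\la^{0.97}).
\]
\end{pro}

\begin{pro}\label{alg}
Let $\log\la\ge\Lambda^4/3$. Suppose that a real algebraic number $\theta$ satisfies $d(\theta)+\mu(\theta)\le\la^{3/\Lambda}$ and $|u-\theta|\le e^{-10\la}$. Then $\Psi(\la)\le e^{-4A}$.
\end{pro}

We first combine them.

\begin{lem}\label{scales}
Let $J$ be a power of two with $2^J\ge A^{1/4}$. There is a non-empty set of integers $\J(J)\subset[J/\Lambda,J]$ such that, with $\omega(J)=AJ/\#\J(J)$,
\[
2^j\ge A^{1/8}\quad\text{and}\quad\Psi(2^j)\le e^{-\omega(J)}\qquad(j\in\J(J)).
\]
Moreover $\omega(J)\le12\Lambda A$, and $\omega(J)=2A$ if $J\le\Lambda^4$.
\end{lem}

\begin{proof}
Call $j$ exceptional if $\Psi(2^j)>\exp(-a^{-1/4})$, and note that $12\Lambda A<a^{-1/4}$. If $J\le\Lambda^4$, take the integers in $(J/2,J]$. By Proposition~\ref{approx}, none of them is exceptional.

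Let $J>\Lambda^4$. If some interval $(y,1.1y]\subset[J/\Lambda,J]$ contains no exceptional integer, take the integers in it. Otherwise the exceptional integers $j_1<\dots<j_r$ in $[J/\Lambda,J]$ satisfy $j_1\le1.1J/\Lambda$, $j_{i+1}\le1.1j_i$ and $j_r\ge J/1.1$.

Put $\la=2^{j_i}$. The numbers which Proposition~\ref{approx} attaches to $j_i$ and $j_{i+1}$ differ by at most $2\exp(-\la^{0.97})$. If they were distinct, (C2) would separate them by $\exp(-\la^{0.91})$. So all these numbers equal a single $\theta$, with $d+\mu\le2^{J/\Lambda}$ and $|u-\theta|\le\exp(-2^{0.88J})$. By Proposition~\ref{alg}, we may take the integers in $(J/2,3J/4]$.
\end{proof}

For $m\ge0$ let $\tau_m$ be the first time at which $\langle X_n\rangle\le e^{-m}$. For an interval $D=[m,m']$ let $\E_\eta(D)$ be the part of $\E_\eta$ with $\tau_m\le n<\tau_{m'}$. By the strong Markov property,
\begin{equation}\label{window}
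\EE\bigl[e^{-\E_\eta(D)}\mid X_0,\dots,X_{\tau_m}\bigr]\le\Psi(\la)
\quad\text{if}\quad m+\la+1\le\log|\eta|\le m'+\la/100 .
\end{equation}
Let $\log|\eta|\ge2^J+1$. The intervals $[\log|\eta|-2^j-1,\ \log|\eta|-2^j/100]$, with $j\in\J(J)$ in one residue class modulo $7$, are disjoint. Hence
\begin{equation}\label{pointwise}
\EE\,e^{-\E_\eta}\le e^{-AJ/7}\qquad(\log|\eta|\ge2^J+1).
\end{equation}
Taking the largest admissible $J$ and using \eqref{fourier}, we obtain Theorem~\ref{decay}.

\subsection{Proof of Theorem \ref{main}}
Let $j$ belong to one of the sets $\J(J)$, and put $\ell=2^{j-10}$. A \emph{$j$-block} is an interval $[m,m+\ell)$ with $m\ge0$ and $\ell\mid m$. If $m\ge2^{j+1}$, its \emph{window} is $D=[m-2^{j+1},\ m-2^j/200]$. The path in the window can be used to guess a frequency.

\begin{lem}\label{guess}
For every real interval $I$ of length $4e^{m+\ell}$ there is a random variable $\xi_I$, determined by the path up to the end of $D$, with the following property. For each $\xi\in I$, the expectation of
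$e^{-\E_\xi(D)}\one\{|\xi-\xi_I|>e^m\}$, given the path up to the start of $D$, is at most $3\Psi(2^j)^{1/8}$.
\end{lem}

\begin{proof}
Condition on the path up to the start of $D$. Write $\Psi(2^j)=e^{-\omega}$ and $G_\xi=\{\E_\xi(D)\le\omega/8\}$. Since $\E_{\xi-\xi'}\le2\E_\xi+2\E_{\xi'}$, \eqref{window} gives $\PP(G_\xi\cap G_{\xi'})\le e^{-\omega/2}$ whenever $\xi,\xi'\in I$ and $|\xi-\xi'|>e^m$.

Choose $\xi_1,\xi_2,\ldots\in I$ for as long as possible, so that each $G_{\xi_i}$ adds probability more than $e^{-\omega/4}$ to the union of the previous ones. The list has at most $e^{\omega/4}$ terms. Let $\xi_I$ be the first $\xi_i$ for which $G_{\xi_i}$ occurs, or $0$ if there is none. Then $\PP(G_\xi,\ |\xi-\xi_I|>e^m)\le2e^{-\omega/4}$, while $e^{-\E_\xi(D)}\le e^{-\omega/8}$ outside $G_\xi$.
\end{proof}

We use the intervals $I=[(b-2)e^{m+\ell},(b+2)e^{m+\ell}]$ with $b\in\Z$. A block \emph{fails} for $\xi$ if it has no window, or if $|\xi-\xi_I|>e^m$ for one of the at most five intervals $I\ni\xi$. For a block with a window and $j\in\J(J)$, the conditional expectation of $e^{-\E_\xi(D)}\one\{\text{the block fails}\}$ is therefore at most $e^{-\omega(J)/10}$.

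Choose a power of two $J_0$ with $B:=2^{J_0}\in[A^{1/4},A^{1/2}]$, and put $J_i=2^iJ_0$. Fix $r\ge2$ and $N=2^{J_r}$. The dyadic subintervals of $[0,N)$ of length $2^{J_i}$ form \emph{generation} $i$, for $0\le i\le r$. An integer $m\in[0,N)$ is \emph{$i$-bad} for $\xi$ if the $j$-block containing $m$ fails for at least half of the $j\in\J(J_i)$.

Let $\T(\xi)$ be the random tree, possibly empty, defined as follows. An interval of generation $i$ belongs to $\T(\xi)$ if it contains an $i$-bad integer and, when $i<r$, its parent belongs to $\T(\xi)$. A node of generation $i$ has cost $J_i$, and $|\T|$ denotes the total cost of a tree $\T$. A node of generation $i$ has $2^{J_i}$ possible positions in its parent, so at most $8^S$ trees have cost $S$.

\begin{lem}\label{kraft}
For every path, $\int_{|\xi|\le e^N}e^{-5B|\T(\xi)|}\,d\xi\le4$.
\end{lem}

\begin{proof}
Given the path and $\T=\T(\xi)$, we construct $\xi^{(N)}=0,\xi^{(N-1)},\dots,\xi^{(0)}$ with $|\xi^{(m)}-\xi|\le e^m$. If $m$ lies in a node of generation $0$, one of the seven numbers $\xi^{(m+1)}+be^m$, $|b|\le3$, will do.

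Otherwise let $i$ be the generation of the largest interval which contains $m$ and is not in $\T$. Then $m$ is not $i$-bad. For $j\in\J(J_i)$ consider the $j$-block containing $m$. The approximation already constructed at its right endpoint singles out an interval $I\ni\xi$, and hence a guess $\xi_I$. More than half of these guesses are within $e^m$ of $\xi$, so we let $\xi^{(m)}$ be their median. No choice is involved here.

Thus $\{\xi:\T(\xi)=\T\}$ has measure at most $2\cdot7^{B|\T|}$. It remains to sum over $\T$.
\end{proof}

\begin{lem}\label{pack}
Put $g=\lceil\log_2\Lambda\rceil+2$. If $|\T|\ge12gJ_r$, then for every $\xi$,
\[
\EE\bigl[e^{-\E_\xi}\one\{\T(\xi)=\T\}\bigr]\le4^{|\T|}\exp(-cA|\T|/g).
\]
\end{lem}

\begin{proof}
Keep only the generations in a residue class modulo $g$ whose nodes have total cost $S\ge|\T|/g$. The three leftmost intervals of all generations together cost at most $6J_r\le S/2$. For every other kept node, of generation $i$ say, specify an $i$-bad integer in it and the $j\in\J(J_i)$ for which the block of this integer fails. There are at most $4^{|\T|}$ specifications, and we fix one.

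All the specified blocks have windows. Give weight $\omega(J_i)$ to the windows of generation $i$. The total weight is at least $AS/4$.

The window of the $j$-block containing $m$ lies in $[m-3\cdot2^j,\ m-2^j/200]$ and has length at least $2^j$. Hence the windows of a node $Q$ lie in the union $Q^*$ of $Q$ and the three preceding intervals of its generation. Also, each point lies in at most $40$ windows of any one generation.

For every node $Q$ of a kept generation $i-g$, delete the windows of generation $i$ which meet $Q^*$. These windows are longer than $Q^*$, so there are at most $80$ of them. The last sentence of Lemma~\ref{scales} gives $\omega(J_i)\le AJ_{i-g}/640$. Hence weight at least $AS/8$ remains.

The remaining windows of different generations are disjoint, so the whole family has multiplicity at most $40$. It therefore contains a disjoint subfamily of weight at least $AS/320$. Apply the bound for failing blocks successively to the windows of this subfamily.
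\end{proof}

Let $p=A^{2/5}=a^{-1/500}$ and $p'=p/(p-1)$. Since $pBg=o(A)$, Lemma~\ref{pack} gives
\[
\EE\,e^{-\E_\xi+10pB|\T(\xi)|}\le e^{120pBgJ_r}+1.
\]
If $|\xi|\ge e^{\sqrt N}$, then $\EE e^{-\E_\xi}\le e^{-AJ_r/28}$, by \eqref{pointwise} with $J=J_{r-2}$. The Cauchy--Schwarz inequality now yields $\EE e^{-\E_\xi+5pB|\T(\xi)|}\le e^{-cAJ_r}$. By H\"older's inequality,
\[
\bigl(\EE\,e^{-\E_\xi}\bigr)^{p'}\le e^{-cAJ_r/p}\;\EE\,e^{-5B|\T(\xi)|}.
\]
By Lemma~\ref{kraft}, the integral of the left side over $e^{\sqrt N}\le|\xi|\le e^N$ is at most $4e^{-cAJ_r/p}$. As $r$ varies these ranges cover a neighbourhood of infinity, and the bounds are summable. So $\widehat\nu_a\in L^{p'}$ by \eqref{fourier}. Theorem~\ref{main} follows from the Hausdorff--Young inequality.

\section{Proof of Proposition \ref{approx}}

Fix $\eta$ for which the probability defining $\Psi(\la)$ exceeds $\exp(-a^{-1/4})$. Note that $\log(1/a)\le C\log\la$. For an integer $w$ with $\log^2\la\le w\le\la^{1/3}$, put $n=\lceil\la/(aw)\rceil$. Call $Q\in\Z[X]$ \emph{$w$-small} if
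\[
\deg Q\le n/2,\qquad\|Q\|_1\le e^{w/10},\qquad|Q(u)|\le e^{-2\la}.
\]

\begin{lem}\label{thue}
There is a primitive $P_w\in\Z[X]$ which divides every $w$-small polynomial and satisfies
\[
\deg P_w\le C\la/w,\qquad\log M(P_w)\le C(aw+\log\la),\qquad|P_w(u)|\le e^{-\la/6}.
\]
\end{lem}

\begin{proof}
We claim that some rectangle $[t_0,t_0+n]\times[s-w,s+w]$ with levels in $[\la/4,3\la/4]$ has no hot site. Suppose not. Follow the walk for $\lfloor\la a^{-3/2}\rfloor$ steps after its level first drops below $\la/2$. The increments of the level have mean $-\chi$ and are $O(a)$. By Hoeffding's maximal inequality, the level moves by more than $\la/8$ with probability at most $2\exp(-c\la a^{-1/2})$. Until it does so, Lemma~\ref{hit}(ii) applies to each of $cwa^{-1/2}$ consecutive periods of length $3n$. So the probability of no mark is at most $3\exp(-ca^{-1/2})$, contrary to the choice of $\eta$.

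Put $k=\lfloor w/2\rfloor$ and $K_t=(1-U)^kK(t_0+t,s)$ for $0\le t\le n-w$. By Lemma~\ref{smooth},
\[
|K_t-\eta'u^t|\le e^{-w/6},\qquad\text{where}\quad\eta'=\eta\langle(t_0,s)\rangle a^{2k},\quad e^{\la/5}\le|\eta'|\le e^\la.
\]
If $Q=\sum q_iX^i$ is $w$-small, then the integers $\sum q_iK_{t+i}$ have modulus less than $1$ and hence vanish.

Suppose that $n'\le n/2$, $b\le e^{w/20}$ and $(b+1)^{n'}\ge e^{3\la}$. By the pigeonhole principle there is a non-zero $w$-small polynomial of degree less than $n'$ with coefficients bounded by $b$. In particular there are such polynomials $Q_0$ and $Q_1$ with $\deg Q_0\le C\la/w$ and $\|Q_1\|_1\le n\lceil e^{7aw}\rceil$.

Extend $(K_t)$ to an infinite rational sequence by the recurrence $Q_0$. Let $P_w$ be a primitive generator of its annihilator in $\Q[X]$. A $w$-small polynomial annihilates the sequence at more than $\deg Q_0$ initial positions, and hence everywhere. So it is divisible by $P_w$. Applied to $Q_0$ and $Q_1$, this gives the first two bounds. Finally, $|\eta'P_w(u)|\le\|P_w\|_1\le e^{\la/100}$.
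\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
\emph{Step 1: $\la$ is large.} Take $w=\lceil\log^2\la\rceil$. Some root $\alpha$ of $P_w$ satisfies $|u-\alpha|\le e^{-cw}<a^2/2$, so $0<|\alpha|<1$. Consider the polynomials of degree less than $n/2$ with coefficients $0,1$. If two of them take values at $u$ within $e^{-2\la}$ of each other, then they agree at $\alpha$. So they take at most $e^{3\la}$ values at $\alpha$. By (C4) and (C5),
\[
c/\log^3\la\le\min(1,\mu(\alpha))\le Ca\log^2\la .
\]
Hence $\log\la>a^{-1/6}$. In particular $1/a=\la^{o(1)}$.

\smallskip\emph{Step 2: choice of $\theta$.} Let $w$ be $\lceil\la^{0.01}\rceil$ or $\lceil\la^{0.015}\rceil$. Write $P_w=\prod G_i$ with $G_i$ irreducible. Let $\theta_i$ be the root of $G_i$ nearest to $u$, with invariants $d_i,\mu_i$. Then $|G_i(u)|\ge2^{-d_i}|G_i'(\theta_i)||u-\theta_i|$. By (C2) and Lemma~\ref{thue},
\[
\sum_i\log\frac1{|u-\theta_i|}\ge\frac\la6-Ca\la,\qquad
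\sum_i\Bigl(wd_i+\frac{\la\mu_i}{aw}\Bigr)\le C\la .
\]
Hence one of these roots, say $\theta$, satisfies
\begin{equation}\label{share}
E:=\min\Bigl(\la,\log\frac1{|u-\theta|}\Bigr)\ge c\Bigl(wd+\frac{\la\mu}{aw}\Bigr).
\end{equation}
It follows that
\[
\chi/2\le\mu\le Caw,\qquad E\ge\la^{1-o(1)}/w,\qquad d(\mu+\log\la)\le CaE.
\]
By (C2), the last inequality forces $\theta=\bar\theta$.

We claim that for one of the two values of $w$,
\begin{equation}\label{sharp}
E^2\ge\la d\log^2\la .
\end{equation}
If \eqref{sharp} fails, then \eqref{share} gives $E=\la^{1+o(1)}/w$, $d\le\la^{0.98+o(1)}$ and $\mu\le\la^{o(1)}$. If it fails for both values of $w$, the two numbers $\theta$ have different $E$ and so are distinct. But they are within $\exp(-\la^{0.985-o(1)})$ of each other, which contradicts (C2).

Fix $w$ and $\theta$ satisfying \eqref{sharp}. It only remains to bound $d$.

\smallskip\emph{Step 3: the degree.} Suppose that $d>\la^{0.8}$. Take $Q$ from (C3). Then $\theta$ is a simple root of $Q$, and $|Q(u)|\le e^{-E/2}$. Put
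\[
m=\lceil4\la/E\rceil,\qquad w'=\lfloor\la/(5amd)\rfloor .
\]
Then $cw/a\le w'\le\la^{1/3}$ and $w'\ge cE/(ad)$. By \eqref{share} and \eqref{sharp},
\[
\log\|Q^m\|_1\le Cm(\mu+\log\la)\le Caw+CE/(d\log\la)\le w'/10.
\]
So $Q^m$ is $w'$-small, and $P_{w'}$ divides it.

Since $\deg P_{w'}\le Camd$, the multiplicity $m'$ of $\theta$ in $P_{w'}$ is at most $Cam$. In particular $m'=0$ if $E=\la$. In every case $|u-\theta|^{m'}\ge e^{-Ca\la}$.

Write $Q=(X-\theta)Q_2$. By (C1), $|Q_2(\theta)|=|Q'(\theta)|\ge e^{-CaE}$, and hence $|Q_2(u)|\ge e^{-CaE}$. Taking the product over the roots $\alpha$ of $Q_2$, we find
\[
\prod\min(1,|u-\alpha|)\ge\frac{|Q_2(u)|}{4^dM(Q)}\ge e^{-CaE}.
\]
Therefore $|P_{w'}(u)|\ge e^{-Ca\la-CamE}\ge e^{-Ca\la}$. This contradicts Lemma~\ref{thue}.
\end{proof}

\section{Proof of Proposition \ref{alg}}

Put $\De=\lceil\la^{3/\Lambda}\rceil$. Then $\De$ exceeds any fixed power of $e^A$, $1/a$ and $\log\la$, while $\la$ exceeds any fixed power of $\De$. By the Markov property we may assume that the origin has level in $[\la-1,\la]$. Put $T=\lfloor0.98\la/\chi\rfloor$. The arithmetic estimates below are used only at sites with
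\[
-\la^{2/3}\le t\le T+\la^{2/3},\qquad|s|\le\la^{2/3}.
\]
Such a site has level $\la-\chi t+o(\la)\in[\la/60,2\la]$.

\subsection{An algebraic invariant}
Put
\[
\tilde a=\sqrt{1-\theta},\qquad\varphi=\frac{1+\tilde a}{1-\tilde a},\qquad F=\Q(\tilde a),\qquad[x]=\theta^t\varphi^s .
\]
In our region $\langle x\rangle/[x]=1+O(e^{-9\la})$. Let $\sigma$ run over the places of $F$, and let $\sigma_0$ be the given real place. Sums over $\sigma$ are weighted by local degrees, so that $\sum_\sigma\log|r|_\sigma=0$ for $r\ne0$. Write $h(r)=\sum_\sigma\log^+|r|_\sigma$ and $H=h(\theta)$. Then $H=[F:\Q(\theta)]\mu$ and $h(\varphi)\le C\De$.

Suppose that $\mu<1/4$. By (C4), the number $1-\theta$ has the negative conjugate $1-1/\theta$, so it is not a square in $\Q(\theta)$. Hence $H=2\mu$. Moreover, $F$ has an automorphism which fixes $\theta$ and inverts $\varphi$, so $\theta$ and $\varphi$ are multiplicatively independent. Whatever the size of $\mu$, we conclude that
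\begin{equation}\label{two}
H\ge2\log(1/\theta).
\end{equation}

If $\mu\ge1/4$, put $m=1$. If $\mu<1/4$, choose a prime $m\in[\chi^{-1},\chi^{-1}\log^2(1/a)]$ such that no other conjugate of $\theta$ has $m$th power $\theta^m$. This is possible because the interval contains more than $1/\chi$ primes. Indeed, each unsuitable prime gives its own conjugate of modulus $\theta$, and there are at most $\mu/\log(1/\theta)<1/\chi$ of those.

Let $G$ and $G_m$ be the minimal polynomials of $\theta$ and $\theta^m$. Put
\begin{gather*}
k=\lceil3m\mu\rceil\le Cm\mu,\qquad P(X)=G_m(X)(1-X)^{10\De},\\
\Gamma(X,Y)=(Y-\varphi^{-1})(1-X)^k\,\frac{P(X^m)}{X^m-\theta^m}\in F[X,Y].
\end{gather*}
Note that $k\le C\De$ and $M(P)^2=e^{2m\mu}\le2^k$. Define
\[
\gamma(x)=\Gamma(U,V)K(x),\qquad\beta(x)=\gamma(x)/[x].
\]
Call a site \emph{regular} if there is no hot site within distance $R=\De^2$ of it, in the maximum norm.

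\begin{lem}\label{beta}
{\rm(i)} If $x$ is regular, then $\beta$ is constant on the sites within distance $1$ of $x$.

{\rm(ii)} There are $b_\sigma\ge0$ with $\sum_\sigma b_\sigma\le\De^3$, and $\kappa\ne0$ with $|\log|\kappa||\le\De^4$, such that for every $x$,
\[
|\gamma(x)|_\sigma\le e^{b_\sigma}\quad(\sigma\ne\sigma_0),\qquad|\gamma(x)-\kappa\eta[x]|\le e^{b_{\sigma_0}}.
\]
\end{lem}

\begin{proof}
(i) Within distance $R/2$ of $x$ we have $WK=K$ and $G(U)(1-U)^{10\De}K=0$. Indeed, the last expression is an integer, and by Lemma~\ref{smooth} its modulus is at most $e^{2\la}|G(u)|+\|G\|_12^{-5\De}<1$.

By the choice of $m$, the polynomial $(X-\theta)P(X^m)/(X^m-\theta^m)$ is divisible by $G(X)(1-X)^{10\De}$. So $\gamma=(V-\varphi^{-1})f$, where $Uf=\theta f$ and $Wf=f$ near $x$. Since $4/\theta-2=\varphi+\varphi^{-1}$, we get $(V-\varphi)(V-\varphi^{-1})f=0$. Thus $U\gamma=\theta\gamma$ and $V\gamma=\varphi\gamma$ near $x$.

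(ii) The coefficients of $\Gamma$ are bounded at $\sigma$ by
\[
\max(1,|\theta|_\sigma)^{11m\De}\max(1,|\varphi|_\sigma^{-1}),
\]
with an extra factor $e^{C\De}$ at the archimedean places. As $K$ is integer valued, this settles the finite places.

For a complex embedding $\sigma$ we have
\[
\sigma\gamma(x)=\eta\langle x\rangle\Gamma^\sigma(u,v)-\Gamma^\sigma(U,V)\e(x).
\]
The first term is $\eta[x]\Gamma^\sigma(\theta,\varphi)+O(1)$, and the second is controlled by the coefficients. If $\sigma\theta\ne\theta$, the last factor of $\Gamma^\sigma$ vanishes at $\theta$. If $\sigma\theta=\theta$ and $\sigma\ne\sigma_0$, then $\sigma\varphi=\varphi^{-1}$, and the first factor vanishes at $\varphi$. Finally,
$\kappa=\Gamma(\theta,\varphi)=(\varphi-\varphi^{-1})(1-\theta)^kP'(\theta^m)$ is non-zero and has $h(\kappa)\le\De^4$.
\end{proof}

The term $\kappa\eta$ cancels in differences of values of $\beta$. So at every place, including $\sigma_0$,
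\begin{equation}\label{diff}
\bigl|(\beta(x')-\beta(x))[x]\bigr|_\sigma\le2e^{b_\sigma}\max\bigl(1,|[x-x']|_\sigma\bigr),
\end{equation}
and the factor $2$ can be omitted at the finite places.

\subsection{Quiet sites and their labels}
Put $\rho=\chi$ if $\theta,\varphi$ are multiplicatively independent, and $\rho=a$ otherwise. For a small absolute constant $c_0$ put
\[
\delta=c_0\min(1,\rho m)/k,\qquad n=\De^{40},\qquad L=m\De^{34}.
\]
In this subsection the constants $c,C$ do not depend on $c_0$. A site $x$ is \emph{quiet} if the walk from $x$ is marked within $3n$ steps with probability at most $\delta$.

Fix $x=(t_x,s_x)$. A \emph{row} is a set $\{t\}\times[s_x-10\sqrt n,s_x+10\sqrt n]$. It is \emph{clean} if all its sites are regular, in which case $\beta$ is constant on it. A \emph{period} is a time interval $[bL,(b+1)L)\subset[t_x+n,t_x+2n]$ with $b\in\Z$. It is \emph{stable} if at least $90\%$ of its rows are clean and $\beta$ takes the same value on all its clean rows.

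\begin{lem}\label{stable}
If $x$ is quiet, then at least three quarters of the periods are stable.
\end{lem}

\begin{proof}
Suppose that $n/100$ of the rows in $[t_x+n,t_x+2n]$ are not clean. Near these rows we find $cn/R$ hot sites whose times are $R$-separated. In Lemma~\ref{hit}(i) the first mean is then at least $c\sqrt n/R$, and the second is at most $\sum_{i\le3n/R}C(iR)^{-1/2}\le C\sqrt n/R$. So a mark has probability at least $c$, which is impossible for small $c_0$. Hence at least $89\%$ of the periods have $90\%$ of clean rows.

Suppose that a period is crossed by no segment of regular sites on a line $s=\text{const}$ with $|s-s_x|\le10\sqrt n$. Apply Lemma~\ref{hit}(ii) with length $2L$ and width $R$, starting $2L+R$ steps before the period. If the walk then has $|s-s_x|\le5\sqrt n$, it is marked within $5L$ steps with probability at least $c/R$. If this happens for $10\%$ of the periods, we get $c\De^5$ disjoint trials. The walk keeps $|s-s_x|\le5\sqrt n$ for $3n$ steps with probability at least $0.9$, so this again contradicts quietness.

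In a period which is crossed by such a segment, $\beta$ is the same on all clean rows by Lemma~\ref{beta}(i).
\end{proof}

The next lemma is the heart of the proof. The hot sites may meet every line $s=\text{const}$ and still be rarely visited, so Lemma~\ref{beta}(i) alone does not suffice.

\begin{lem}\label{glue}
If $x$ is quiet, then $\beta$ takes the same value on the clean rows of all stable periods.
\end{lem}

\begin{proof}
Suppose that the stable periods with indices $b_0<b_1$ carry the values $\beta_0\ne\beta_1$. We construct a random element of $F$ and estimate its Shannon entropy in two ways.

\smallskip\emph{Step 1: a broken line.} Let $q(y)$ be the probability that the walk from $y$ is marked within $7L$ steps. Let $y_b$ be the position at time $(b-2)L$ of the walk from $x$, for $b_0\le b<b_1$. Counting the first mark gives
\[
\EE\sum_b\one\{\text{no mark before }y_b\}\,q(y_b)\le7\delta.
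\]
We may therefore fix a trajectory with $|s-s_x|\le5\sqrt n$ for which the numbers $q_b=q(y_b)$ satisfy $\sum q_b\le14\delta$.

Let $z_0=0,z_1,\dots,z_{L-1}$ be a new copy of the walk. Let $s_b$ be independent uniform integers in $[-\sqrt L,\sqrt L]$, and put
\[
x_b=y_b+(2L,s_b),\qquad x_b'=x_b+(L,0).
\]
The \emph{probes} of $b$ are the sites $x_b+(m\tau,\iota)$ with $0\le\tau<L/m+\deg P$ and $\iota\in\{0,1\}$. The law of a probe is at most $C$ times the law of the walk from $y_b$ at the same time.

Let $\psi(y)$ be the probability that the walk from $y$ visits a hot site before time $(b+4)L$. Thus $\psi(y_b)\le Cq_b$. For a probe $y$ put
\[
\Phi(y)=\sum_{i<L}\EE_{y+z_i}\,\e(X_{2k})^2 .
\]
Call $y$ \emph{bad} if $\Phi(y)\ge k$, or if $\psi(y+z_i)\ge1/4$ for some $i$. Otherwise call it \emph{good}. The second condition holds with probability at most $Cq_b$, by the strong Markov property.

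To handle the first condition, continue the walk $y+z_i$ and put marks on it. Restrict the sum $\Phi(y)$ to those $i$ before which there is no mark. The expectation of the restricted sum is at most
\[
3\sum_i\PP(\text{the first mark lies in }[i,i+2k])\le Ckq_b.
\]
The restriction has no effect outside an event of probability $Cq_b$. Hence $\EE\min(\Phi(y),k)\le Ckq_b$. Summing over all probes of all $b$, we obtain
\begin{equation}\label{theta}
\EE\,\Theta\le Ck\delta L/m\le Cc_0\rho L,\qquad\text{where}\quad
\Theta=k\,\#\{\text{bad probes}\}+\sum_{y\ \mathrm{good}}\Phi(y).
\end{equation}

\smallskip\emph{Step 2: isolated hot sites.} Choose $k'=Ck^2$ with the following property: if $y'$ is in the cone of height $2k$ at $y$, then the laws of the walks from $y$ and $y'$, taken $k'$ steps after the time of $y'$, differ by at most $1/4$ in total variation.

Call a hot site in $y_b+[2L,5L]\times[-5\sqrt L,5\sqrt L]$ \emph{isolated} if, with probability at least $1/2$, the walk from it meets no hot site from its $k'$th step until time $(b+4)L$.

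Take a maximal family of isolated sites with $k$-separated $s$-coordinates, and let $r$ be its size. For each member consider the event that the walk from $y_b$ visits it and then avoids the hot sites in the above sense. Each event has probability at least $c/\sqrt L$. Two of them can occur together only if the two sites are visited within $k'$ steps of each other. By the Gaussian bound and the separation, the probabilities of the pairwise intersections sum to at most $Cr/\sqrt L$. The second moment inequality gives $\psi(y_b)\ge cr/\sqrt L$, so $r\le Cq_b\sqrt L$.

Call an index $i$ \emph{lost} if, for some $b$, the $s$-coordinate of $x_b+z_i$ is within $2k+1$ of that of an isolated site. By the randomness of the $s_b$, this has probability at most $\sum_bCkq_b\le Cc_0$.

Suppose that all $z_i$ have $|s|\le3\sqrt L$, that $y$ is a good probe, and that $i$ is not lost. A hot site in the cone of height $2k$ at $y+z_i$ would be isolated, by the choice of $k'$. So there is no such site, and Lemma~\ref{smooth} gives
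\begin{equation}\label{good}
\sum_{i\text{ not lost}}|(1-U)^k\e(y+z_i)|^2\le2^{-k}\Phi(y).
\end{equation}

\smallskip\emph{Step 3: the lower bound.} There is a place $\sigma$ with $\log|[z]|_\sigma=c_\sigma\log[z]$ for all $z\in\Z^2$, such that either $\sigma$ is finite and $c_\sigma\ne0$, or $|c_\sigma|\ge c\rho/\chi$. In the independent case take $\sigma_0$. In the dependent case such a proportionality holds at every place. If $c_\sigma=0$ at all finite places, then $\tilde a$ is a non-zero algebraic integer, so $|\tilde a|_\sigma\ge1$ at some archimedean place. There
\[
|\theta\varphi|_\sigma+|\theta/\varphi|_\sigma=|1+\tilde a|_\sigma^2+|1-\tilde a|_\sigma^2\ge4,
\]
whence $|c_\sigma|\ge c/a$, as required.

Call $i,i'$ \emph{close} if $|\log[z_i-z_{i'}]|\le C\chi/\rho$. If a set of indices contains no close pair, then its signed sums $\sum\pm[z_i]$ are all distinct, as one sees at the place $\sigma$. The walk $\log[z_i]$ has drift $\log\theta\sim-\chi$ and steps $O(a)$. By the Gaussian bound, it spends expected time at most $Cy/\chi$ within distance $y\ge a$ of its starting point. So the expected number of close pairs is at most $CL/\rho$.

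We now fix the $z_i$ and $s_b$ so that all $z_i$ have $|s|\le3\sqrt L$, at most $L/10$ indices are lost, there are at most $CL/\rho$ close pairs, and $\Theta\le Cc_0\rho L$. At least $0.7L$ indices $i$ are not lost and have both $x_{b_0}+z_i$ and $x'_{b_1-1}+z_i$ in clean rows. By Tur\'an's theorem, they contain a set $I$ of size at least $c\rho L$ without close pairs.

Let $\zeta_i$, $i\in I$, be independent fair signs, and put
\[
Y(y)=\sum_{i\in I}\zeta_i\,\beta(y+z_i)[z_i]=[y]^{-1}\sum_{i\in I}\zeta_i\,\gamma(y+z_i).
\]
Then
\begin{equation}\label{total}
Y(x'_{b_1-1})-Y(x_{b_0})=(\beta_1-\beta_0)\sum_{i\in I}\zeta_i[z_i]
\end{equation}
has entropy at least $c\rho L$. This variable is the sum of the increments $Y(x_{b+1})-Y(x'_b)$ and $Y(x_b')-Y(x_b)$, which we estimate in turn.

\smallskip\emph{Step 4: increments at a fixed time.} By \eqref{diff}, the values of $[x_b'](Y(x_{b+1})-Y(x_b'))$ are bounded at each place by $e^{b'_\sigma}$, where $b'_\sigma\ge0$ and $b':=\sum b'_\sigma\le C\De\sqrt n$. By the product formula, two distinct values differ by at least $e^{-b'}$ at some archimedean place. So there are at most $\exp(C\De^2\sqrt n)$ values. As there are at most $\De^6$ such increments, their entropies sum to at most $\De^{29}$.

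\smallskip\emph{Step 5: increments along a line.} Fix $b$ and $\iota$, and write $y^\tau=x_b+(m\tau,\iota)$. Put
\[
K_\tau=\sum_{i\in I}\zeta_i(1-U)^kK(y^\tau+z_i),\qquad
\e_\tau=\sum_{i\in I}\zeta_i(1-U)^k\e(y^\tau+z_i).
\]
Let $S$ be the shift in $\tau$, and let $D=\deg P$. The sum $K_\tau+\e_\tau$ is a multiple of $u^{m\tau}$, so $P(S)(K+\e)=O(e^{-\la})$.

Put $f=\frac{P(S)}{S-\theta^m}K$ and $g=P(S)K$. The increment $Y(x_b')-Y(x_b)$ is determined by the two values, for $\iota=0,1$, of
\begin{equation}\label{tele}
\theta^{-L}f_{L/m}-f_0=\sum_{\tau<L/m}\theta^{-m(\tau+1)}g_\tau .
\end{equation}
The left side involves only the first $D$ and the last $D$ terms $K_\tau$. Call the other indices \emph{inner}. At each bad inner probe, move the integer part of $\e_\tau$ into $K_\tau$. This changes neither \eqref{tele} nor $K+\e$.

We reveal an approximation $\hat\e$ to $\e$, as follows. At the $2D$ outer indices, round $\e_\tau$ to accuracy $e^{-\De^2}$. At a bad inner probe, round $\e_\tau\in[0,1)$ to a neighbouring multiple of $2^{-k}$, independently at random and without bias. At a good inner probe put $\hat\e_\tau=0$. The entropy of $\hat\e$ is at most $C\De^3+Ck\,\#\{\text{bad }y^\tau\}$. Let $\e^\circ=\e-\hat\e$ at the inner indices and $\e^\circ=0$ elsewhere. Then
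\begin{equation}\label{events}
g=-P(S)\hat\e-P(S)\e^\circ+O(e^{-\De^2/2}).
\end{equation}

For a root $\alpha$ of $P$, let $\alpha^*=\alpha$ if $|\alpha|\le1$, and $\alpha^*=1/\bar\alpha$ otherwise. Put
\[
Q(z)=\prod_\alpha(1-\alpha^*z)^{-1},\qquad\Pi(z)=z^DP(1/z)Q(z).
\]
The real power series $Q$ has constant term $1$, and its first $L$ coefficients are at most $e^{C\De\log\De}$. The function $\Pi$ is holomorphic on the closed unit disc and has modulus $M(P)$ on the circle.

Convolve \eqref{events} with the coefficients of $Q$, and recall that $\e^\circ_\tau=0$ for $\tau<D$. We find that the integer $g_\tau$ lies within $|\Xi_\tau|+1/10$ of a function of $\hat\e,g_0,\dots,g_{\tau-1}$, where $\Xi_\tau=(\Pi*\e^\circ)_{\tau+D}$. So $g_\tau$ differs from the integer nearest to that function by at most $C\Xi_\tau^4$. An integer random variable with first absolute moment $y$ has entropy at most $C\sqrt y$. Hence the entropy of $g_\tau$, given $\hat\e,g_0,\dots,g_{\tau-1}$, is at most $C(\EE\,\Xi_\tau^4)^{1/2}$.

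The variable $\Xi_\tau$ is the sum of a linear form in the signs, coming from the good probes, and a linear form in the rounding errors. Given the signs, these errors are independent, centred and bounded by $2^{-k}$. Apply Khinchin's inequality to both forms, and then Parseval's identity and \eqref{good}. This gives
\[
\sum_\tau(\EE\,\Xi_\tau^4)^{1/2}\le CM(P)^2\Bigl(2^{-k}\sum_{y^\tau\ \mathrm{good}}\Phi(y^\tau)+4^{-k}\#\{\text{bad }y^\tau\}\Bigr).
\]

Recall that $M(P)^2\le2^k$. Summing over $b$ and $\iota$ and adding Step~4, we see that \eqref{total} has entropy at most
$C\Theta+\De^{30}\le Cc_0\rho L+\De^{30}$. Since $\rho L\ge\De^{33}$, this contradicts Step~3 when $c_0$ is small.
\end{proof}

We now fix $c_0$, and call the common value in Lemma~\ref{glue} the \emph{label} of the quiet site $x$. It equals $\beta(x')$ for some $x'$ within distance $2n$ of $x$. By Lemma~\ref{stable}, two quiet sites which are one step apart share a stable period, and they have overlapping clean rows in it. So they have the same label.

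\subsection{Counting the changes of label}
Follow the walk from the origin. At the first time at which it is not quiet, start an \emph{episode} of $3n$ steps. After that episode, wait for the next non-quiet time, and so on. Put $N_0=\lceil5A/\delta\rceil$. Then
\begin{equation}\label{N0}
N_0\le CA\mu\chi^{-1}\log^2(1/a)\le\De^2,\qquad\text{and}\quad N_0\le CA\mu/a\ \text{ in the dependent case.}
\end{equation}
Each episode contains a mark with conditional probability at least $\delta$. So the probability that $N_0$ episodes start by time $T$, and no mark occurs by time $T+3n$, is at most $e^{-5A}$.

Write $X_t=(t,s_t)$. Outside an event of probability $1/\De$ we have
\begin{equation}\label{typical}
|s_t-s_{t'}|\le\De\sqrt{|t-t'|}\qquad(0\le t,t'\le T+3n),
\end{equation}
and then the level stays above $\la/100$ until time $T+3n$. It is therefore enough to show that the paths which satisfy \eqref{typical} and start fewer than $N_0$ episodes by time $T$ have probability at most $1/\De$. This will give $\Psi(\la)\le e^{-5A}+2/\De\le e^{-4A}$.

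Consider such a path. Removing the episodes from $[0,T]$ leaves at most $N_0$ intervals, which we call \emph{runs}. The label is constant on each run. An \emph{$\ell$-run} is a run of length at least $3\ell$. If $\ell\ge n$, the gaps left in $[0,T]$ by the $\ell$-runs have length at most $\De^3\ell$. Let $\N(\ell)$ be the number of pairs of consecutive $\ell$-runs with different labels. Clearly $\N(\ell)<N_0$. Put $\ell_0=\lceil\sqrt\la\,\rceil$.

\begin{lem}\label{life}
$\N(\ell_0)\ge cH/\chi$.
\end{lem}

\begin{proof}
Suppose that the labels at times $t<t'$ agree. Then $\beta(x)=\beta(x')$ for some $x,x'$ within distance $2n$ of $X_t,X_{t'}$. By Lemma~\ref{beta}(ii), we have $\gamma(x')\ne0$, $\log|\gamma(x')|\le\la-\chi t'+o(\la)$, and
\[
\log|\gamma(x')|_\sigma\le b_\sigma-\log^+|[x-x']|_\sigma\qquad(\sigma\ne\sigma_0).
\]
By \eqref{typical}, the power of $\varphi$ in $[x-x']$ has height $o(\la)$. The product formula and \eqref{two} give
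\[
(t'-t)H/2\le(t'-t)\bigl(H-\log(1/\theta)\bigr)\le\la-\chi t'+o(\la).
\]
Thus no label spans more than $3\la/H$ steps, whence $\N(\ell_0)\ge H/(5\chi)-2$. Also, the first and the last $\ell_0$-run cannot have the same label, since this would give $0.98\la\le0.02\la+o(\la)$. So $\N(\ell_0)\ge1$, and the lemma follows.
\end{proof}

In the dependent case Lemma~\ref{life} contradicts \eqref{N0}, and we are done. Assume from now on that $\theta,\varphi$ are multiplicatively independent. Define $\ell_{i+1}=\lceil\ell_i^{1/20}\rceil$ for as long as $\ell_i\ge\De^{1000}$. The number of such steps is at least $\log_{20}\Lambda-C$.

\begin{lem}\label{double}
Outside an event of probability $1/\De$, the paths under consideration satisfy $\N(\ell_{i+1})\ge2\N(\ell_i)$ for all $i$.
\end{lem}

\begin{proof}
The function
\[
h([x])=\tfrac12\sum_\sigma\bigl|t\log|\theta|_\sigma+s\log|\varphi|_\sigma\bigr|
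\]
extends to a seminorm on $\R^2$ which is at most $C\De|x|$. By (C4), it is at least $1/\De$ on $\Z^2\setminus\{0\}$. Its open ball of radius $1/\De$ therefore has area at most $4$, by Minkowski's theorem, and contains a disc of radius $c/\De^2$. It follows that $|x|\le C\De^3h([x])$. Hence for non-zero $r\in F$, the set
\[
\mathcal G(r,\ell)=\{x\in\Z^2:\ h(r[x])\le\ell^{1/10}\}
\]
has at most $\De^7\ell^{1/5}$ elements.

Let $\ell=\ell_i\ge\De^{1000}$, and let $t<t'\le T$ be multiples of $\ell$ with $t'-t\le\De^4\ell$. Let $\Omega_{t,t'}$ be the following event: fewer than $N_0$ episodes start before $t$, the pairs $(0,t)$ and $(t,t')$ satisfy \eqref{typical}, and $X_t,X_{t'}$ are quiet with labels $\beta\ne\beta'$. On this event $[t,t']$ meets one of the first $N_0$ episodes. So for given $\ell$, at most $C\De^{10}$ of these events occur on any path.

The event $\Omega_{t,t'}$ and the labels $\beta,\beta'$ are determined by $X_0,\dots,X_t$ and $X_{t'}$. Given these, the path in between is a bridge. At a time in $[t+\ell,t'-\ell]$, its position has a shifted hypergeometric law with variance at least $c\ell$, so it equals any given site with probability at most $C/\sqrt\ell$.

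We exclude the event that some $\Omega_{t,t'}$ occurs and the walk visits $\mathcal G(\beta-\beta',\ell)$ during $[t+\ell,t'-\ell]$. Its probability is at most $\sum_iC\De^{17}\ell_i^{-3/10}\le1/\De$.

Now take two consecutive $\ell_i$-runs with labels $\beta\ne\beta'$. It suffices to show that some $\ell_{i+1}$-run between them has a third label. Suppose not. Then among the $\ell_{i+1}$-runs from the first of our two runs to the second, some consecutive pair has labels $\beta$ and $\beta'$. Let $x$ be the last site of the earlier run of this pair. Both labels are values of the function $\beta(\cdot)$ at sites within distance $C\De^3\ell_{i+1}$ of $x$. By \eqref{diff},
\[
h\bigl((\beta-\beta')[x]\bigr)\le\De^5\ell_{i+1}\le\ell_i^{1/10}.
\]
Choose multiples $t,t'$ of $\ell_i$ in our two $\ell_i$-runs, at distance between $\ell_i$ and $2\ell_i$ from their facing ends. Then $\Omega_{t,t'}$ occurs, and the walk visits $x\in\mathcal G(\beta-\beta',\ell_i)$ during $[t+\ell_i,t'-\ell_i]$. This has been excluded.
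\end{proof}

Since $\log2/\log20>1/5$, Lemmas~\ref{life} and~\ref{double} show that outside the excluded event
\[
N_0>c\Lambda^{1/5}H/\chi\ge cA^{6/5}\mu/\chi .
\]
This contradicts \eqref{N0} for small $a$. Proposition~\ref{alg} is proved, and with it Theorems~\ref{main} and~\ref{decay}.

\begin{re}
\begin{itemize}
\item[(1)] The constant $a_0$ is effective but very small. We prove nothing about $a\in[a_0,\sqrt3/2]$, and we do not know whether the density in Theorem~\ref{main} is always bounded.
\item[(2)] Algebraic numbers of very small Mahler measure, should they exist, are handled by \eqref{two}. This inequality fails for a Bernoulli convolution with a Salem parameter, so the argument does not decide whether all Bernoulli convolutions with parameter near $1$ are absolutely continuous.
\end{itemize}
\end{re}

\begin{thebibliography}{99}

\bibitem{BoV} E. Bombieri and J. Vaaler, \textit{On Siegel's lemma}, Invent. Math. {\bf 73} (1983), 11--32.

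\bibitem{BV1} E. Breuillard and P. P. Varj\'u, \textit{On the dimension of Bernoulli convolutions}, Ann. Probab. {\bf 47} (2019), 2582--2617.

\bibitem{BV2} E. Breuillard and P. P. Varj\'u, \textit{Entropy of Bernoulli convolutions and uniform exponential growth of linear groups}, J. Anal. Math. {\bf 140} (2020), 443--481.

\bibitem{Do} E. Dobrowolski, \textit{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. {\bf 34} (1979), 391--401.

\bibitem{Er} P. Erd\H os, \textit{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. {\bf 62} (1940), 180--186.

\bibitem{Ga} A. M. Garsia, \textit{Arithmetic properties of Bernoulli convolutions}, Trans. Amer. Math. Soc. {\bf 102} (1962), 409--432.

\bibitem{KK} S. Kittle and C. Kogler, \textit{On absolute continuity of inhomogeneous and contracting on average self-similar measures}, arXiv:2409.18936.

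\bibitem{KK2} S. Kittle and C. Kogler, \textit{On $L^p$ density of self-similar measures and Bernoulli convolutions}, arXiv:2611.17277.

\bibitem{LV} E. Lindenstrauss and P. P. Varj\'u, \textit{Random walks in the group of Euclidean isometries and self-similar measures}, Duke Math. J. {\bf 165} (2016), 1061--1127.

\bibitem{Ma} K. Mahler, \textit{An inequality for the discriminant of a polynomial}, Michigan Math. J. {\bf 11} (1964), 257--262.

\bibitem{PSS} Y. Peres, K. Simon and B. Solomyak, \textit{Absolute continuity for random iterated function systems with overlaps}, J. London Math. Soc. (2) {\bf 74} (2006), 739--756.

\bibitem{SSS} S. Saglietti, P. Shmerkin and B. Solomyak, \textit{Absolute continuity of non-homogeneous self-similar measures}, Adv. Math. {\bf 335} (2018), 60--110.

\bibitem{Sa} R. Salem, {\em Algebraic Numbers and Fourier Analysis}, Heath, Boston, 1963.

\bibitem{Sm} C. J. Smyth, \textit{On the product of the conjugates outside the unit circle of an algebraic integer}, Bull. London Math. Soc. {\bf 3} (1971), 169--175.

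\bibitem{Va} P. P. Varj\'u, \textit{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. {\bf 32} (2019), 351--397.

\end{thebibliography}
\end{document}
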